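\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}

\DeclareMathOperator{\ex}{ex}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title[The weak linkage conjecture for large even $k$]{Thomassen's weak linkage conjecture for a large even number of pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thomassen conjectured in 1980 that the edge-connectivity needed to join any $k$ pairs of vertices by edge-disjoint paths is $k$ when $k$ is odd, and $k+1$ when $k$ is even.

The best general bounds so far were found by Huck in 1991. They are $k+1$ and $k+2$ respectively, so each exceeds the conjectured value by one.

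We prove the optimal bound $k+1$ for all sufficiently large even $k$.
\end{abstract}

\maketitle

\section{Introduction}

Our graphs are loopless multigraphs, and they are finite unless we say otherwise. A \emph{linkage} for pairs $\{s_1,t_1\},\dots,\{s_k,t_k\}$ of vertices is a family of edge-disjoint paths, the $i$th of which joins $s_i$ to $t_i$. A graph is \emph{weakly $k$-linked} if any $k$ pairs have a linkage. Let $g(k)$ be the least edge-connectivity that guarantees this property.

Taking all pairs equal shows that $g(k)\geq k$. For even $k$, Thomassen \cite{Th80} observed that $g(k)\geq k+1$: consider the antipodal pairs on a cycle of length $2k$ whose edges have multiplicity $k/2$. A linkage would use every edge, although each vertex has even degree and is the end of just one path. His \emph{weak linkage conjecture} says that these lower bounds are exact.

This is known for $k\leq 4$, see \cite{HKS,Ma85,Ok84}. For general $k$, Okamura \cite{Ok90} reached a bound of about $4k/3$, and the best result since 1991 has been the following.

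\begin{thm}[Huck \cite{Hu}]
We have $g(k)\leq k+1$ for odd $k$, and hence $g(k)\leq k+2$ for even $k$.
\end{thm}

Recent work on the conjecture has run parallel to that on Nash-Williams's orientation problem for infinite graphs. Ok, Richter and Thomassen \cite{ORT} analysed liftings in order to find linkages in infinite graphs. Assem, Koloschin and Pitz \cite{AKP} used a refinement of this analysis to obtain the optimal orientation theorem for locally finite graphs with countably many ends, and Assem and Richter \cite{AR} then carried Huck's theorem over to all infinite graphs. The orientation problem has now been solved in full by Assem, Mahmoud and Miraftab \cite{AMM}. For linkages, by contrast, the optimal bound has been missing even in finite graphs. We determine it for infinitely many $k$.

\begin{thm}\label{main}
For every sufficiently large even $k$, every $(k+1)$-edge-connected graph is weakly $k$-linked. Thus $g(k)=k+1$ for all such $k$.
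\end{thm}

We do not prove the whole conjecture: odd $k$ and small even $k$ remain open, and our argument is for finite graphs only.

The plan is to choose two vertices, the \emph{hubs}, and to send all but at most six of the paths through one of them. This is a two-commodity flow problem, which is governed by cuts once the degrees have the right parities. The difficulty is that correcting the parities costs edges, while some cuts have none to spare. In Section~\ref{sec_lanes} we arrange the vertices in two \emph{lanes} that display all nearly minimum cuts between the hubs. In Section~\ref{sec_route} we use the lanes to assign the pairs to the hubs and to correct the parities. Suitable hubs are found in Sections~\ref{sec_hubs} and~\ref{sec_main}.

\section{Liftings and small cuts}

From now on $k$ is a large even integer, $K=k+1$, and $G$ is a $K$-edge-connected graph on the vertex set $V$, with $k$ given pairs of distinct vertices. The $2k$ members of the pairs are the \emph{terminals}. Several terminals may sit at one vertex, and $\tau(X)$ counts the terminals in $X$ with multiplicity. We always take $k$ large in terms of all other constants, and $\alpha\ll\beta$ means that $\alpha>0$ is small enough in terms of $\beta$.

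We write $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$. The edge-boundary of $X$ is $\partial X$, and $d(X)=|\partial X|$. For $\emptyset\neq X\subsetneq V$ put
\[\ex(X)=d(X)-K\geq 0\qquad\text{and}\qquad a(X)=2K-d(X).\]
We call $\ex(X)$ the \emph{excess} of $X$, and $X$ is \emph{tight} if its excess is $0$. Recall that
\begin{align}
d(X)+d(Y)&=d(X\cap Y)+d(X\cup Y)+2e(X\sm Y,Y\sm X),\label{sub}\\
d(X)+d(Y)&=d(X\sm Y)+d(Y\sm X)+2e\big(X\cap Y,V\sm(X\cup Y)\big).\label{posi}
\end{align}
Two sets \emph{cross} if they divide $V$ into four non-empty \emph{corners}. By \eqref{sub} and \eqref{posi}, each corner of crossing sets $X,Y$ has excess at most $\ex(X)+\ex(Y)$.

In a family of sets, the \emph{private part} of a member consists of its vertices that lie in no other member. The family is \emph{irredundant} if all private parts are non-empty. The next lemma extends the classical cut inequality for three sets, see \cite[\S6]{Lo}.

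\begin{lemma}\label{cover}
Let $Z_1,\dots,Z_n\subsetneq V$ be an irredundant family with a common vertex and with private parts $P_1,\dots,P_n$. Put $I(v)=\{i\colon v\in Z_i\}$ and $L=\{v\colon |I(v)|\geq3\}$. Let $w$ be the number of edges $uv$ for which $I(u)$ and $I(v)$ are distinct sets of size $2$. Then
\[\sum_i a(Z_i)\leq 2K-\sum_i\ex(P_i)-\ex(L)-w,\]
where the term $\ex(L)$ is omitted if $n\leq 2$.
\end{lemma}

\begin{proof}
The case $n=1$ is clear. For $n\geq2$ put $L_j=\{v\colon|I(v)|\geq j\}$. It suffices to show that
\[\sum_i d(Z_i)\geq\sum_i d(P_i)+\sum_{j=3}^n d(L_j)+w.\]
Consider an edge $uv$ with $I(u)\neq I(v)$, and let $\alpha=|I(u)|\leq|I(v)|=\beta$. On the left it is counted $|I(u)\triangle I(v)|$ times. On the right it is counted at most $\beta-\alpha$ times if $\alpha<\beta$, and at most twice if $\alpha=\beta$.
\end{proof}

We shall often use the following consequence of the case $n=3$.
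\begin{equation}\label{three}
\parbox{0.85\textwidth}{\emph{In an irredundant family of sets $X$ with $d(X)<4K/3$, no vertex lies in three members.}}
\end{equation}
In particular, any union of such sets with a common vertex is the union of at most two of them.

To \emph{lift} edges $sx,sy$ is to replace them by an edge $xy$, or to delete them if $x=y$.

\begin{thm}[Mader \cite{Ma78}]\label{mader}
If a vertex $s$ has degree at least $4$ and meets no cut-edge, then some two edges at $s$ can be lifted without lowering the local edge-connectivity between any two other vertices.
\end{thm}

\textbf{For the rest of the paper, $G$ and its $k$ pairs form a counterexample to Theorem~\ref{main} with $|V|+|E(G)|$ minimal.} Reductions of the following kind are familiar from \cite{Hu,Ok90}.

\begin{lemma}\label{reduce}
All degrees in $G$ are at most $K+1$, and $|V|\leq 12K$. No two tight sets cross, and if $X\subsetneq X'$ are tight then $\tau(X'\sm X)>0$.
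\end{lemma}

\begin{proof}
One lift at a vertex of degree at least $K+2$ would give a smaller counterexample. So would lifting all edges at a non-terminal of degree $K+1$ and deleting it. Hence all degrees are at most $K+1$, and non-terminals have degree $K$.

If tight sets $X,Y$ crossed, then $X\cap Y$ and $X\sm Y$ would be tight, and so $d(X)=K$ would be even.

Suppose that $X\subsetneq X'$ are tight and $\tau(X'\sm X)=0$. Take $K$ edge-disjoint paths from $X$ to $V\sm X'$, replace each by a single edge, and delete $X'\sm X$. A cut of the new graph that splits at most one of $X$ and $V\sm X'$ has the size of a cut of $G$. A cut that splits both also has at least $K$ edges, since every cut of the graph induced by a tight set has at least $K/2$ edges. So we have a smaller counterexample, a contradiction.

It follows that a tight set without terminals is a singleton. It also follows that the tight cuts with terminals on both sides induce distinct, non-crossing bipartitions of the terminals, so there are at most $4k$ of them. Every edge $uv$ between non-terminals lies in one of these cuts. Otherwise the vertices other than $u,v$ stay pairwise $K$-edge-connected in $G-uv$, and we can lift all remaining edges at $u$ and at $v$ and delete these two vertices. Thus $|E(G)|\leq 4kK+2k(K+1)$, which gives $|V|\leq 12K$.
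\end{proof}

\section{Two lanes between two hubs}\label{sec_lanes}

Fix distinct vertices $r_1,r_2$, the \emph{hubs}, and a constant $0<\gamma\leq1/100$. A set of vertices is \emph{separating} if it contains $r_1$ but not $r_2$. It is \emph{narrow} if in addition its excess is at most $\gamma K$. By Lemma~\ref{reduce}, $\{r_1\}$ and $V\sm\{r_2\}$ are narrow. A \emph{class} is a maximal set of vertices that no narrow set splits. A walk is \emph{monotone} if it never enters a narrow set from outside. So a monotone walk crosses the boundary of a narrow set at most once.

Nearly minimum cuts are known to be arranged much like the cuts of a cycle \cite{Be}. We need such an arrangement to be realised by walks that use few edges of any cut.

\begin{thm}\label{lanes}
Let $0<p\leq 1/9$ be a constant. Then $V$ has a partition into two linearly ordered \emph{lanes}, the first of which begins with $r_1$ and ends with $r_2$, and $G$ has edge-disjoint spanning subgraphs $G_1,\dots,G_9$, with the following properties.
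\begin{enumerate}[label=(\roman*)]
\item $d_{G_j}(X)\leq 2p\,d(X)$ for all $X\subseteq V$ and all $j$.
\item For each lane, every $G_j$ contains a monotone $r_1$--$r_2$ walk that visits the vertices of the lane in order. In particular, a narrow set meets each lane in an initial segment.
\item Every $X\subseteq V$ is a union of at most $16p\,d(X)+2$ intervals of lanes.
\item Every class lies in one lane, or is the union of two sets of excess at most $8\gamma K$ each of which lies in one lane.
\end{enumerate}
\end{thm}

\begin{proof}
Say that a class $C'$ is \emph{higher} than a different class $C$, and that $C$ is \emph{lower} than $C'$, if every narrow set containing $C'$ contains $C$. We use the same words for subsets of classes. This is a partial order with least element $\{r_1\}$ and greatest element $\{r_2\}$.

Let $C$ be any other class. Let $D$ be the intersection of the narrow sets containing $C$, and let $U$ be the union of those avoiding $C$. Both have excess at most $2\gamma K$, by \eqref{three} and \eqref{sub}. We have $C=D\sm U$. The lower vertices form $D\cap U$, and the higher ones form $V\sm(D\cup U)$. By \eqref{sub},
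\[\ex(D\cap U)+\ex(D\cup U)+2e(C,U\sm D)\leq 4\gamma K.\]
Hence $d(C)\leq d(D)+d(D\cap U)\leq(2+6\gamma)K$. If $G[C]$ has a cut with fewer than $\gamma K$ edges, fix one and call its two sides \emph{cells}; they have excess at most $8\gamma K$. Otherwise $C$ itself is a cell, and so are $\{r_1\}$ and $\{r_2\}$. In either case, every cut of the graph induced by a cell has at least $\gamma K$ edges.

Suppose that a cell $S\subseteq C$ sends $x$ edges to higher vertices and $y$ edges to lower ones. It has at most $3\gamma K$ other boundary edges, so $x+y\geq(1-3\gamma)K$. Since $(D\cap U)\cup S$ and $(D\cup U)\sm S$ have at least $K$ boundary edges, we also have $|x-y|\leq7\gamma K$. Thus every cell other than $\{r_2\}$ sends at least $0.45K$ edges upwards, and every cell other than $\{r_1\}$ sends at least $0.45K$ edges downwards.

Let $\preceq$ be the smallest reflexive and transitive relation on the cells such that $S\preceq T$ whenever
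\begin{enumerate}[label=(\alph*)]
\item at least $\gamma K$ edges join $S$ to higher cells $S'$ with $S'\preceq T$, or
\item at least $\gamma K$ edges join $T$ to lower cells $T'$ with $S\preceq T'$.
\end{enumerate}
If $S\preceq T\neq S$ then $T$ is higher than $S$, so $\preceq$ is a partial order. By induction, $\{r_1\}\preceq S\preceq\{r_2\}$ for all cells $S$.

\begin{clm}
The order $\preceq$ has no antichain of size $3$.
\end{clm}

\begin{proof}
Let $S,R,T$ be an antichain, listed so that no cell is higher than a later one. Let $X$ consist of the classes of $S$ and $R$ and all classes lower than one of them. It is the union of two intersecting sets of excess at most $2\gamma K$, and $r_2\notin X$, so $d(X)\leq1.04K$. All upward edges of $R$ leave $X$.

Suppose first that $T\cap X=\emptyset$. Keeping $X$ fixed, replace $S$ by a higher cell in $X$, or $T$ by a lower cell outside $X$, for as long as this is possible subject to $S\not\preceq R$, $S\not\preceq T$ and $R\not\preceq T$. By (a), fewer than $2\gamma K$ upward edges of $S$ end in cells $S'$ with $S'\preceq R$ or $S'\preceq T$. The other upward edges of $S$ leave $X$, as $S$ cannot be replaced. Likewise, by (b), all but $2\gamma K$ downward edges of $T$ end in $X\sm(S\cup R)$. So $d(X)\geq(0.45+0.43+0.43)K$, a contradiction.

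If $T\subseteq X$, then all upward edges of $T$ leave $X$ as well. We replace only $S$, and count the upward edges of all three cells to reach the same contradiction.
\end{proof}

By Dilworth's theorem the cells form two $\preceq$-chains, and we may put both hubs into the first. The unions of these chains are the lanes, so (iv) holds.

Place the edges independently into at most one $G_j$ each, choosing every $j$ with probability $p$. By Karger's bound \cite{Ka}, a graph with $n$ vertices and edge-connectivity $c$ has $O(n^{2\alpha})$ cuts of size at most $\alpha c$. As $|V|\leq12K$, Chernoff's inequality and a union bound give an outcome in which (i) holds, every cell is connected in every $G_j$, and every $G_j$ meets each of the $O(K^2)$ edge sets in (a) and (b) that have size at least $\gamma K$.

If $S\preceq T$, then $G_j$ contains an $S$--$T$ walk each step of which stays in its cell or moves to a higher one. This follows by induction on the number of cells that are higher than $S$ and lower than $T$. Order each lane cell by cell along its chain. Within a cell, use the depth-first order of a spanning tree of the cell in $G_1$. Then (ii) holds. In $G_1$ each of the two walks can be chosen to use every edge at most four times. So a set $X$ splits at most $8d_{G_1}(X)$ pairs of consecutive vertices of lanes, which gives (iii).
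\end{proof}

The walks in (ii) are the \emph{walks of the lane}. A \emph{rung} is an edge of $G$ with one end in each lane.

\section{Routing through the hubs}\label{sec_route}

Fix constants $0<\eps\leq\gamma\leq1/100$ and two hubs, and apply Theorem~\ref{lanes} with $p=\eps/1000$. Call a set $Z\neq V$ \emph{critical} if it contains both hubs and
\[d(Z)+\tau(Z)\leq(2+\eps)K.\]
These are the sets that the terminals outside may find hard to enter. A \emph{splitting} of $Z$ is a partition $(Z_1,Z_2)$ of $Z$ such that $Z_1$ and $V\sm Z_2$ are narrow. We call $Z$ \emph{loose} if it has a splitting with $100\,e(Z_1,Z_2)\leq\tau(Z)$.

\begin{thm}\label{route}
Each of the following conditions implies that the $k$ pairs have a linkage, and so none of them holds in $G$.
\begin{enumerate}[label=(\Alph*)]
\item Every critical set is loose.
\item Every critical set $Z$ has a splitting and satisfies $d(Z)+\tau(Z)\geq2k$. Moreover, some four pairs have all their terminals in one class, in one lane, and outside all critical sets.
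\item There is a partition of $V$ into non-empty sets $M_1,M_2,F,F'$ such that $M_1$ and $V\sm M_2$ are narrow, $\tau(M_1\cup M_2)\leq k/4$, and all but at most $\eps K/2$ rungs lie in $G[M_1]\cup G[M_2]$. Moreover, every critical set $Z$ that is not loose has these properties:
\begin{itemize}
\item $Z$ contains one of $F,F'$ and avoids the other;
\item $(Z\sm M_2,Z\cap M_2)$ and $(Z\cap M_1,Z\sm M_1)$ are splittings;
\item at least $\tau(V\sm Z)+3$ edges of $\partial Z$ lie in $G[M_1]\cup G[M_2]$.
\end{itemize}
\end{enumerate}
\end{thm}

The proof needs two known tools. Suppose that some of the pairs have been given signs. The \emph{positive} pairs are to be routed through $r_1$ and the \emph{negative} ones through $r_2$. Let $\tau_+$ and $\tau_-$ count their terminals, and put
\[\tau'=\tau_++\tau_-,\qquad \chi=\tau_+-\tau_-,\qquad \rho(X)=\tau_+(V\sm X)+\tau_-(X).\]
Let $f_+$ arise from $\tau_+$ by subtracting $\tau_+(V)$ at $r_1$, and $f_-$ from $\tau_-$ by subtracting $\tau_-(V)$ at $r_2$. We use the max-flow min-cut theorem in the following form.
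\begin{equation}\label{flow}
\parbox{0.85\textwidth}{\emph{If $f\colon V\to\mathbb Z$ satisfies $|f(X)|\leq d_H(X)$ for all $X\subseteq V$, then some of the edges of $H$ can be oriented so that every vertex $v$ has net outflow $f(v)$.}}
\end{equation}
The first tool is a form of the two-commodity theorem of Rothschild and Whinston \cite{RW}.

\begin{lemma}\label{twocom}
Let $H$ be a graph on $V$ with $d_H(v)\equiv\tau'(v)\pmod 2$ for all $v$. Suppose that $d_H(X)\geq\rho(X)$ for all separating $X$, and that $d_H(Z)\geq\tau'(V\sm Z)$ for all $Z$ containing both hubs. Then the signed pairs have a linkage in $H$.
\end{lemma}

\begin{proof}
The inequalities say that $|f_+(X)|+|f_-(X)|\leq d_H(X)$ for all $X$. Apply \eqref{flow} to $f_++f_-$ and to $f_+-f_-$. Each time the unoriented edges form a graph with even degrees, so we obtain two orientations of all of $H$ with these net outflows. In the first orientation, the edges on which the two agree have net outflow $f_+$, and the other edges have net outflow $f_-$. So there are edge-disjoint paths from all positive terminals to $r_1$ and from all negative terminals to $r_2$.
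\end{proof}

The second is the standard colouring for two permutations, see \cite{Sp}.

\begin{lemma}\label{orders}
Given two linear orders on a finite set, its elements can be labelled $\pm1$ so that every initial segment of the first order has sum in $\{0,1,2\}$, and every final segment of the second has sum in $\{-1,0,1\}$.
\end{lemma}

\begin{proof}
Match consecutive elements of the first order, leaving out its first element $x$. Match consecutive elements of the second order, starting from its end. The union of two matchings is bipartite. Take a proper $2$-colouring in which $x$ gets $+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{route}]
At most six pairs will receive explicit \emph{routes}, and all others will receive signs. The \emph{load} of a narrow set $X$ is $\rho(X)$ plus the number of times that the routes cross $\partial X$.

\medskip
\textbf{Step 1: Signs.} A pair is \emph{one-sided} if its terminals lie in one lane, and \emph{two-sided} otherwise. The \emph{direct route} of a one-sided pair is the part of a walk of its lane between its terminals. It crosses the boundary of a narrow set once if the set splits the pair, and otherwise not at all. In case (B), we first give direct routes to the four special pairs and put them aside.

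Order the two-sided pairs by their terminals in the first lane and by their terminals in the second lane, and sign them by Lemma~\ref{orders}. Let $X$ be narrow. A pair $\{s,t\}$ of sign $c$ with $s$ in the first lane contributes $1+c\,(\mathbf 1_{t\notin X}-\mathbf 1_{s\in X})$ to $\rho(X)$. So the total contribution of the two-sided pairs exceeds their number by at most $1$.

Now consider the one-sided pairs of one lane, if there are any. Give a direct route to one whose earlier terminal is as late as possible. Order the others by their later terminals and by their earlier terminals, and sign them by Lemma~\ref{orders}. A pair of sign $c$ contributes $1-c$, $1$ or $1+c$ to $\rho(X)$, according as it lies inside $X$, is split by $X$, or lies outside $X$. The signs of the pairs inside $X$ have sum at least $0$. The signs of those outside have sum at most $1$, and if there are any such pairs then the direct route contributes $0$. So the one-sided pairs of this lane contribute at most their number.

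Hence every narrow set has load at most $k+1=K$, and less than $K$ in case (B).

\medskip
\textbf{Step 2: Two shortcuts.} In case (A) all signed pairs are \emph{eligible}, in case (B) none is, and in case (C) the eligible pairs are the signed pairs with both terminals in $F\cup F'$. A pair is \emph{after} a rung if neither terminal precedes the end of the rung in its own lane. Being \emph{before} a rung is defined symmetrically.

Suppose that some rung has an eligible positive pair after it. Choose such a rung $xy$ so that as many tight separating sets as possible avoid $\{x,y\}$. Remove the sign of one such pair and give it a route, called a \emph{shortcut}. If the pair is one-sided, this is its direct route. Otherwise it runs backwards along a walk of one lane to the rung, across the rung, and forwards along a walk of the other lane. The shortcut crosses the boundary of a narrow set $X$ at most as often as the pair has terminals outside $X$. So no load increases, and the load of every narrow set avoiding $\{x,y\}$ drops by $2$.

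Symmetrically, consider the rungs other than one just crossed that have an eligible negative pair before them. If there are any, choose one whose ends lie in as many tight separating sets as possible, and make a second shortcut. The load of every narrow set containing both ends of this rung drops by $2$.

At least seven of the graphs $G_j$ contain neither chosen rung. Use a different one of these for each route, and keep one in reserve. Choose a path inside each route, and delete the edges of these edge-disjoint paths to obtain $G^\circ$. It remains to link the signed pairs in $G^\circ$.

\medskip
\textbf{Step 3: Cuts with room to spare.} In Step 1, the value of $\chi$ on an initial segment of a lane was made up of three sums over initial segments of orders from Lemma~\ref{orders}, each of absolute value at most $3$. So after Step 2 it has absolute value at most $12$. Thus $|\chi(X)|\leq24$ if $X$ is narrow or $X=V$. By Theorem~\ref{lanes}(iii), $|\chi(X)|\leq400p\,d(X)$ for all $X\neq V$. Consequently,
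\[\rho(X)=\tau_+(V)-\chi(X)\leq k+12+400p\,d(X).\]
Let $H$ arise from $G$ by deleting edges of $G_1\cup\dots\cup G_9$ and at most $\eps K/2+2$ further edges. Then $d_H(X)\geq(1-18p)d(X)-\eps K/2-2$ for all $X$. Since $p=\eps/1000$ and $\eps\leq\gamma$, it follows that
\begin{align}
d_H(X)&\geq\rho(X)&&\text{if $X$ is separating but not narrow,}\label{wide}\\
d_H(Z)&\geq\tau(V\sm Z)&&\text{if $Z$ contains both hubs but is not critical.}\label{noncrit}
\end{align}
For narrow $X$ put $\sigma(X)=d_{G^\circ}(X)-\rho(X)$. Then $\sigma(X)\geq0$, and if $\sigma(X)=0$ then $X$ is tight and has load $K$.

\medskip
\textbf{Step 4: Parities.} By Step 3, we may apply \eqref{flow} to $G^\circ$ and $f_+-f_-$. Let $J_0$ be the set of unoriented edges. Call a set $J$ of edges on $V$, not necessarily from $G$, \emph{feasible} if it has the same degree parities as $J_0$ and $d_J(X)\leq\sigma(X)$ for all narrow $X$. Then $J_0$ is feasible. Moreover, $d_{G^\circ-J_0}(v)\equiv\tau'(v)$ for all $v$, and so $d_{J_0}(X)\equiv\sigma(X)\pmod2$ for all narrow $X$.

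Let $\Gamma$ be a cycle of new edges that runs from $r_1$ through the first lane to $r_2$, and then backwards through the second lane to $r_1$. Every narrow set $X$ has $d_\Gamma(X)=2$. Replace each edge of $J_0$ that is not a rung by the path in $\Gamma$ that joins its ends within their lane, adding modulo $2$. This gives a feasible set that consists of edges of $\Gamma$ and rungs from $G^\circ$. Among all such feasible sets, let $J_1$ have the fewest rungs, say $t$.

For a rung $e$, write $e\subseteq X$ if $X$ contains both its ends and $e\cap X=\emptyset$ if $X$ contains neither. Let $e,e'$ be two rungs of $J_1$. They form a cycle with one path of $\Gamma$ in each lane, and adding this cycle to $J_1$ modulo $2$ removes both rungs. For narrow $X$, this can increase $d_{J_1}(X)$ only if $X$ contains one of $e,e'$ and avoids the other. By minimality such an $X$ exists. So the rungs of $J_1$ can be listed as $e_1,\dots,e_t$ in the order of both lanes.

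Now do this for $e_i$ and $e_{i+1}$. Feasibility fails at some narrow set $X_i$ with $e_i\subseteq X_i$ and $e_{i+1}\cap X_i=\emptyset$. No rung of $J_1$ lies in $\partial X_i$, so the modified set has at most two edges leaving $X_i$. By parity, $\sigma(X_i)=0$. We can also remove $e_1$ alone, using its cycle with the arc of $\Gamma$ that precedes it in the lanes. Likewise we can remove $e_t$ alone, using the arc that follows it. So if $t\geq1$, there are narrow sets $X_0,\dots,X_t$ with
\[\sigma(X_0)=\dots=\sigma(X_t)=0\quad\text{and}\quad e_i\subseteq X_i\sm X_{i-1}\quad(1\leq i\leq t).\]
These sets are tight, so $X_0\subsetneq\dots\subsetneq X_t$ by Lemma~\ref{reduce}.

No eligible positive pair is after $e_i$. Indeed, the tight separating sets form a chain, so otherwise the first shortcut would have lowered the load of $X_{i-1}$. Similarly, no eligible negative pair is before $e_i$. There are at least $k/2-10$ pairs of each sign, and we can now bound $t$.

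In case (A), suppose that $t\geq2$. Every positive pair has a terminal in $X_1$, and every negative pair has one outside $X_{t-1}$. As $|\chi(X_1)|\leq24$ and $|\chi(V\sm X_{t-1})|\leq48$, we get $\tau(X_1)\geq k-44$ and $\tau(V\sm X_{t-1})\geq k-68$. So $\tau(X_{t-1}\sm X_1)\leq112$, and $t\leq114$ by Lemma~\ref{reduce}.

In case (B) all loads are less than $K$, so $t=0$.

In case (C) there are eligible pairs of both signs. They are after every rung in $G[M_1]$ and before every rung in $G[M_2]$. So no $e_i$ lies in $G[M_1]\cup G[M_2]$, and $t\leq\eps K/2$.

Finally, replace each edge of $\Gamma$ in $J_1$ by the corresponding part of the two walks in the reserved graph $G_j$, again adding modulo $2$. As these walks are monotone, the result is a feasible set $J\subseteq E(G^\circ)$. The graph $H=G^\circ-J$ has the parities required in Lemma~\ref{twocom}. It satisfies $d_H(X)\geq\rho(X)$ for all separating $X$, by feasibility and \eqref{wide}.

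\medskip
\textbf{Step 5: Critical sets.} By Lemma~\ref{twocom} and \eqref{noncrit}, it remains to show that $d_H(Z)\geq\tau'(Y)$ for every critical set $Z$, where $Y=V\sm Z$.

Suppose that $Z$ is loose, as witnessed by $(Z_1,Z_2)$, and put $m=e(Z_1,Z_2)$. Then
\[d_H(Z)\geq\rho(Z_1)+\rho(V\sm Z_2)-2m=\tau'(Y)+2\big(\tau_-(Z_1)+\tau_+(Z_2)-m\big).\]
This suffices if $m=0$. It also suffices if $m\geq1$, because
\[2\big(\tau_-(Z_1)+\tau_+(Z_2)\big)=\tau'(Z)-\chi(Z_1)+\chi(Z_2)\geq 100m-12-24-48\geq2m.\]

In case (B) we have $d(Z)\geq\tau(Y)\geq\tau'(Y)+8$. Since $Z$ has a splitting, the four special routes miss $\partial Z$, and a monotone walk crosses $\partial Z$ at most twice. All other deleted edges lie in at most two direct routes and the two reserved walks. So at most $8$ edges of $\partial Z$ were deleted.

This leaves a set $Z$ in case (C) that is not loose, say with $F\subseteq Z$ and $F'\subseteq Y$. A monotone walk through a vertex of $F$ lies in $Z\sm M_2$ before this vertex and in $Z\sm M_1$ after it. So the walks of a lane that meets $F$ avoid $Y$. It follows that $F$ lies in one lane and $Y$ in the other. A walk of the other lane enters and leaves $Y$ once.

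Hence the reserved walks contain at most two edges of $\partial Z$ in total, and so do the direct routes from Step 1. A shortcut has its ends in $F\cup F'$, so it crosses $\partial Z$ at most once, and only if it has an end in $Y$. No $e_i$ lies in $G[M_1]\cup G[M_2]$. Counting only the edges of $\partial Z$ in that graph, we get $d_H(Z)\geq\tau'(Y)+3-4$. As $d_H(Z)\equiv\tau'(Y)\pmod2$, the proof is complete.
\end{proof}

\section{Small cuts with many terminals on both sides}\label{sec_hubs}

In this section we find hubs whenever some nearly minimum cut has a positive proportion of the terminals on each side. Throughout the section, $\gamma=1/100$.

\begin{prop}\label{nocut}
For every $\theta>0$ there is $\delta>0$ such that, for large $k$, no set $P$ in $G$ satisfies $\ex(P)\leq\delta K$ and $\theta k\leq\tau(P)\leq k$.
\end{prop}

We begin with graphs that resemble Thomassen's cycle.

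\begin{lemma}\label{ring}
Let $\eta\ll\theta\leq1/100$. There is no partition of $V$ into sets $U_0,\dots,U_7$, indexed cyclically, such that $\tau(U_j)\geq\theta k$ for all $j$, $\tau(U_1\cup U_2\cup U_3)\leq k/10$, and every union of four consecutive sets has excess at most $\eta K$ and contains at least $k-\eta K$ terminals.
\end{lemma}

\begin{proof}
Suppose there is one, and take $\eta\ll\eps\ll\theta$. We find hubs that satisfy (C) with
\[M_1=U_1\cup U_2\cup U_3,\qquad M_2=U_5\cup U_6\cup U_7,\qquad F=U_0,\qquad F'=U_4.\]
Note that $\tau(M_1\cup M_2)\leq k/4$ and $\tau(F),\tau(F')\geq0.89k$. A union of at most three consecutive sets is a corner of two unions of four, so its excess is at most $2\eta K$. Hence $e(U_j,U_{j+1})\geq K/2-\eta K$. Call an edge between two non-consecutive sets a \emph{chord}. Then there are at most $16\eta K$ chords.

\medskip
\textbf{The hubs.} For $h=1,2$ let $\mathcal S_h$ consist of the sets $S\subseteq M_h$ for which $d(F\cup S)$ and $d(F'\cup(M_h\sm S))$ are at most $1.2K$. It is a chain: for incomparable members $S,S'$, the sets $F\cup S$, $F\cup S'$ and $F\cup M_{3-h}$ would contradict \eqref{three}. Call $S$ \emph{central} if it lies between the members $U_1$ and $U_1\cup U_2$ of $\mathcal S_1$, or between the members $U_7$ and $U_6\cup U_7$ of $\mathcal S_2$.

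List the terminals as $v_1,\dots,v_{2k}$, passing through $M_1,F',M_2,F$ in turn. Do this so that each member of $\mathcal S_1$ holds an initial segment of the terminals in $M_1$, and each member of $\mathcal S_2$ holds a final segment of those in $M_2$.

For $S\in\mathcal S_h$ put $\Delta(S)=(K+1)/2-e(S,M_h\sm S)$. If $S$ is central then $\Delta(S)=O(\eta)K$, since $\ex(M_h)\leq2\eta K$. If $S\subsetneq S'$ are central and $\Delta(S)\geq1$, then $d(S'\sm S)\geq K$ gives
\[\Delta(S')\leq\Delta(S)+\Delta(S')-1\leq e(S'\sm S,V\sm M_h),\]
and the edges counted on the right are chords. Applying this to consecutive central sets with $\Delta\geq1$, we see that their values of $\Delta$ sum to $O(\eta)K$. For each such $S\in\mathcal S_h$, \emph{forbid} the $\Delta(S)$ terminals on either side of the place where our list passes between $S$ and $M_h\sm S$.

Also forbid all terminals in sets $X\subseteq M_1$ with $d(X)\leq1.2K$ and $\tau(X)<100\,e(X,M_2)$. Applying \eqref{three} to an irredundant cover by such sets shows that these are at most $200\,e(M_1,M_2)=O(\eta)K$ terminals.

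So there is an $i$ such that $v_i\in U_2$ and $v_{i+k}\in U_6$, neither is forbidden, and each is at least $\theta k/4$ places away in the list from every terminal outside its set $U_2$ or $U_6$. Let $r_1=v_i$ and $r_2=v_{i+k}$. Then $M_1$ and $V\sm M_2$ are narrow.

The sets $U_7\cup U_0\cup U_1\cup U_2$ and $U_2\cup U_3\cup U_4\cup U_5$ are narrow too, so they meet each lane in nested sets. Hence $U_7\cup U_0\cup U_1$ lies in one lane and $U_3\cup U_4\cup U_5$ in the other. Therefore every rung outside $G[M_1]\cup G[M_2]$ is a chord, and there are at most $\eps K/2$ of these. Now let $Z$ be critical, and put $Z_h=Z\cap M_h$.

\medskip
\textbf{Case 1:} $Z$ contains neither $F$ nor $F'$. Two applications of \eqref{posi} give $d(Z_1\cup Z_2)\leq d(Z)+4\eta K$. All edges between $Z_1$ and $Z_2$ are chords, so
\[\ex(Z_1)+\ex(Z_2)+\tau(Z)\leq2\eps K.\]
If $Z_1$ meets $U_1$, then it crosses $U_1$, and by \eqref{posi} only $O(\eps)K$ edges join $Z_1\cap U_1$ to $V\sm M_1$. The same holds for $U_3$, so $e(Z_1,V\sm M_1)=O(\eps)K$. Similarly $e(Z_2,V\sm M_2)=O(\eps)K$. If $Z$ met $F\cup F'$, we would now have $d(Z)\geq3K-O(\eps)K$. So $(Z_1,Z_2)$ is a splitting of $Z$. Since $v_i$ is not forbidden, $Z$ is loose.

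\medskip
\textbf{Case 2:} $Z$ contains $F$ or $F'$. The two possibilities are symmetric, so let $F\subseteq Z$. Then $d(Z)\leq1.13K$, and $F'\not\subseteq Z$ because $\tau(Z)\leq(1+\eps)K$. Apply \eqref{sub} to $Z$ and $F\cup M_h$, and then \eqref{posi} to $F\cup Z_h$ and $F'\cup M_h$. This shows that $Z_h\in\mathcal S_h$.

So the terminals in $F\cup Z_1\cup Z_2$ are $v_{i+k-n_2},\dots,v_{2k},v_1,\dots,v_{i+n_1}$ for some $n_1,n_2\geq0$. There are $K+n_1+n_2$ of them, so $\ex(Z)+n_1+n_2\leq\eps K$. Hence $Z_1$ and $Z_2$ are central. Now \eqref{three}, applied to $Z$, $F\cup M_1$ and $F\cup M_2$, shows that $Z\cap F'=\emptyset$. The set $Z$ crosses both $F\cup M_1$ and $F\cup M_2$, and its corners with them give the two splittings required in (C). As the hubs are not forbidden, $\Delta(Z_h)\leq n_h$. Therefore
\[e(Z_1,M_1\sm Z_1)+e(Z_2,M_2\sm Z_2)\geq K+1-n_1-n_2=\tau(V\sm Z)+3.\]
Thus (C) holds, contradicting Theorem~\ref{route}.
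\end{proof}

Given constants $\eps\ll\eta$, call a set $Z\subsetneq V$ \emph{firm} if $d(Z)+\tau(Z)\leq(2+\eps)K$ and every cut of $G[Z]$ has at least $\eta K$ edges. A firm set satisfies $a(Z)\geq\tau(Z)-\eps K$ and $\tau(Z)\leq(1+\eps)K$. On the other hand, a critical set $Z$ that is not firm has a partition into non-empty sets $Z_1\ni r_1$ and $Z_2$ with
\begin{equation}\label{notfirm}
\ex(Z_1)+\ex(Z_2)+\tau(Z)\leq3\eta K.
\end{equation}

\begin{lemma}\label{firm}
Suppose that every member $Z_i$ of the family in Lemma~\ref{cover} is firm or has $a(Z_i)\geq0$. Then at most $7/\eta$ members are firm.
\end{lemma}

\begin{proof}
Let $m\geq3$ members be firm. Lemma~\ref{cover} gives $d(L)\leq(3+m\eps)K$. Each firm member meets both $L$ and its complement, so it spans at least $\eta K$ edges of $\partial L$. Each edge of $\partial L$ is spanned by at most two members. So $m\eta\leq6+2m\eps$.
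\end{proof}

\begin{proof}[Proof of Proposition~\ref{nocut}]
Let $\delta=\eps\ll\eta\ll\theta$, and suppose that $P$ exists. In this proof, the constants in $O(\cdot)$ depend only on $\theta$. Call a terminal $r\in P$ \emph{typical} if
\[a(Q)\leq(5/\theta)\,\tau(P\sm Q)\quad\text{for all non-empty }Q\subseteq P\sm\{r\}.\]
Cover the other terminals of $P$ irredundantly by sets $P\sm Q$ that violate this inequality. Lemma~\ref{cover}, applied to the sets $V\sm Q$, shows that there are at most $2\theta K/5$ such terminals. So at least $\theta k/2$ terminals are typical.

A \emph{side} is a non-empty set $S\subsetneq P$ with $d(S),d(P\sm S)\leq1.05K$. If a set of excess $O(\eta)K$ crosses $P$, then it meets $P$ in a side. By \eqref{three}, there are no three disjoint non-empty sets $T\subseteq P$ with $d(P\sm T)\leq1.1K$; consider the sets $T\cup(V\sm P)$. So no three sides are disjoint and, by \eqref{sub}, no two sides divide $P$ into four non-empty parts.

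Fix a minimal side $S_0$. It follows that every side either contains or avoids $S_0$, and that those containing it form a chain. Hence there are vertices $q,q'\in P$ such that every side contains exactly one of them, and the sides containing $q$ form a chain.

\begin{clm}\label{halves}
For every typical terminal $r$ there are disjoint sets $A_r,B_r$ that avoid $r$, cross $P$, have excess $O(\eta)K$, and contain at least $k-O(\eta)K$ terminals each.
\end{clm}

\begin{proof}
Call a set $S$ \emph{small} if $\ex(S)+\tau(S)\leq3\eta K$. Let $N$ be the union of the small sets containing $r$. If $N\neq\emptyset$, then $\ex(N)+\tau(N)\leq6\eta K$ by \eqref{three} and \eqref{sub}. As $r$ is typical, $d(P\sm N)\geq2K-O(\eta)K$. So $N$ does not cross $P$, which means that $N\subseteq P$. Now $d(P\sm N)=d(P)+d(N)-2e(N,V\sm P)$ gives $e(N,V\sm P)=O(\eta)K$. Both conclusions are trivial if $N=\emptyset$.

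\emph{Exclude} a terminal outside $P$ if it lies in a small set $S$ such that either $S$ meets $P$, or $S\cap P=\emptyset$ and $\tau(S)<100\,e(S,N)$. By \eqref{three}, applied to the sets $S\cup P$, at most $6\eta K$ terminals are excluded for the first reason. By \eqref{three} again, at most $200\,e(N,V\sm P)$ are excluded for the second. So $O(\eta)K$ terminals are excluded.

Suppose that some terminal $r_2\notin P$ is not excluded and lies in no firm set together with $r$. Take $r_1=r$ and $r_2$ as hubs. Every critical set has a partition into small sets $Z_1\ni r$ and $Z_2$, by \eqref{notfirm}. Then $Z_1\subseteq N\subseteq P$, so $r_2\in Z_2$ and $100\,e(Z_1,Z_2)\leq\tau(Z_2)$. Thus (A) holds, contradicting Theorem~\ref{route}.

So the non-excluded terminals outside $P$ are covered by firm sets containing $r$. Let $Z_1,\dots,Z_n$ be a minimal such cover. Each private part $P_i$ has a vertex outside $P$, and $n\eps=O(\eta)$ by Lemma~\ref{firm}.

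Let $I$ be a non-empty set of indices for which $Q=P\sm\bigcup_{i\in I}Z_i$ is non-empty. Lemma~\ref{cover}, applied to $P$ and the sets $Z_i$ with $i\in I$, gives
\begin{equation}\label{withP}
\sum_{i\in I}\tau(Z_i)\leq a(Q)+O(\eta)K\leq\min\big\{K,(5/\theta)\tau(P\sm Q)\big\}+O(\eta)K.
\end{equation}
If $I$ consists of all indices, then the left side is at least $k+\tau(P\sm Q)-O(\eta)K$. The first bound in \eqref{withP} then gives $\tau(P\sm Q)=O(\eta)K$, and the second gives a contradiction. So the sets $Z_i$ cover $P$.

They therefore cover all but $O(\eta)K$ terminals, and $n\geq2$. By Lemma~\ref{cover}, every $P_i$ has excess $O(\eta)K$, and only $O(\eta)K$ terminals are covered more than once. Hence the sets $Z_i$ with $P_i\cap P=\emptyset$ cover only $O(\eta)K$ terminals of $P$. By \eqref{withP}, they contain $O(\eta)K$ terminals altogether. Every other $P_i$ crosses $P$, and there are at most two of these, as no three sides are disjoint. Since $\tau(P_i)\leq(1+\eps)K$, there are exactly two, and they are as required.
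\end{proof}

Name these sets so that $q\in A_r$ and $q'\in B_r$, and put $\varphi(r)=\tau(A_r\cap P)$. The terminal $r$ lies in the side $P\sm B_r$ but not in the side $A_r\cap P$. These two sides belong to our chain and differ by $O(\eta)K$ terminals. So any interval of length $x$ contains $\varphi(r)$ for at most $x+O(\eta)K$ typical terminals $r$.

Some interval of length $k/10$ contains $\varphi(r)$ for at least $\theta k/20$ typical terminals. Among the corresponding sets $A_r$ we can therefore find $A^1,A^2,A^3,A^4$ whose values of $\varphi$ increase in steps of at least $\theta k/100$.

Let $i<j$. Then $A^i\cap P\subsetneq A^j\cap P$. Since $|\tau(A^i)-\tau(A^j)|=O(\eta)K$, the set $A^i\sm A^j$ has at least $\theta k/200$ terminals. So $A^i$ and $A^j$ cross, and $A^j\sm A^i$ has excess $O(\eta)K$. This corner lies in $P$, because otherwise it would meet $P$ in a side containing neither $q$ nor $q'$. Thus the sets $A^i$ increase inside $P$ and decrease outside $P$. Put $U_0=A^1\cap A^4$ and $U_4=V\sm(A^1\cup A^4)$, and
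\[U_j=A^{j+1}\sm A^j,\qquad U_{j+4}=A^j\sm A^{j+1}\qquad(j=1,2,3).\]
This is a partition of $V$ whose unions of four consecutive sets are the $A^i$ and their complements. It contradicts Lemma~\ref{ring}, applied with $\theta/200$ in place of $\theta$.
\end{proof}

\section{The weak linkage theorem for large even $k$}\label{sec_main}

We now know that every nearly minimum cut of $G$ has few terminals on one side. This will give hubs that satisfy condition (B).

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{nocut}, we can choose $\gamma\leq1/100$ so that every cut of excess at most $8\gamma K$ has fewer than $k/100$ terminals on one side. Put $\eta=\gamma/3$ and $\theta=\eta/10$. Let $\delta$ be given by Proposition~\ref{nocut} for this $\theta$, and take $\eps\ll\delta,\eta$. The constants in $O(\cdot)$ now depend only on $\eta$.

Fix any vertex $r_1$. Call a set $Z\subsetneq V$ containing $r_1$ \emph{bad} if it is firm or if $d(Z)+\tau(Z)\leq2k$.

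\begin{clm}\label{goodterminal}
Some terminal lies in no bad set.
\end{clm}

\begin{proof}
Otherwise let $Z_1,\dots,Z_n$ be a minimal cover of the terminals by bad sets, so that $n\geq2$. We use the notation of Lemma~\ref{cover}. A bad set that is not firm satisfies $a(Z)\geq\tau(Z)+2$. If no $Z_i$ were firm, we would have $\sum a(Z_i)\geq2k+4>2K$. So we may assume that $Z_1$ is firm.

By Lemma~\ref{firm}, the negative terms among the numbers $a(Z_i)-\tau(Z_i)$ sum to at least $-O(\eps)K$. In particular,
\begin{equation}\label{lower}
\sum_i a(Z_i)\geq2K-O(\eps)K.
\end{equation}
By Lemma~\ref{cover}, each of $\ex(P_i)$, $w$, $a(Z_i)-\tau(Z_i)$ and the number of terminals covered more than once is at most $O(\eps)K$. As $\tau(P_i)\leq(1+\eps)K$, Proposition~\ref{nocut} gives $\tau(P_i)<\theta k$. So $a(Z_i)\leq2\theta K$ for all $i$. Hence $n\geq3$, and $\ex(L)=O(\eps)K$ as well.

For $i\neq1$ let $W_i=\{v\colon I(v)=\{1,i\}\}$. These sets partition $Z_1\sm(P_1\cup L)$, so
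\[\sum_{i\neq1}d(W_i)\leq d(Z_1)+d(P_1)+d(L)+2w<5K.\]
Thus at most four of them are non-empty. Let $I^*$ consist of the $i\neq1$ with $W_i=\emptyset$, and let $U=\bigcup_{i\in I^*}Z_i\sm L$. For $i\in I^*$ let $P_i'=\{v\notin L\colon I(v)\cap I^*=\{i\}\}$, which contains $P_i$. We claim that
\[\sum_{i\in I^*}d(Z_i)\geq\sum_{i\in I^*}d(Z_i\cap L)+\sum_{i\in I^*}d(P_i')-2e(L,U).\]
An edge inside $L$ is counted equally often on both sides. Edges outside $L$ are treated as in Lemma~\ref{cover}. For an edge $uv$ with $u\in L$ and $v\notin L$, put $\alpha=|I(u)\cap I^*|$ and $\beta=|I(v)\cap I^*|\leq2$. It contributes at least $\alpha-\beta$ on the left and exactly $\alpha-\beta$ on the right. This proves the inequality.

It follows that $\sum_{i\in I^*}a(Z_i)\leq2e(L,U)$. The set $U$ avoids $Z_1$, and the firm set $Z_1$ spans at least $\eta K$ edges of $\partial L$. So $e(L,U)\leq d(L)-\eta K$. At most five indices lie outside $I^*$, and hence
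\[\sum_i a(Z_i)\leq2d(L)-2\eta K+10\theta K\leq2K-\eta K+O(\eps)K,\]
contradicting \eqref{lower}.
\end{proof}

Let $r_2$ be such a terminal. We have $\tau(r_1)\leq k$, and so $\tau(r_1)<k/100$ by the choice of $\gamma$. Thus $\{r_1\}$ is bad, and $r_2\neq r_1$. We verify (B) for these hubs.

A critical set $Z$ contains $r_2$, so it is not bad. Hence $d(Z)+\tau(Z)>2k$, and $Z$ has a partition as in \eqref{notfirm}. The part $Z_1$ is bad, so $r_2\in Z_2$. Therefore $(Z_1,Z_2)$ is a splitting, and $\tau(Z)\leq\gamma K$.

By \eqref{three}, the narrow sets with fewer than $k/100$ terminals cover fewer than $k/50$ terminals. The same holds for the complements of all other narrow sets. The remaining vertices form a class with at least $1.96k$ terminals. By Theorem~\ref{lanes}(iv) and the choice of $\gamma$, this class has a subset $Q$ that lies in one lane and has $\tau(Q)\geq1.96k$. So $Q$ contains both terminals of at least four pairs. No critical set splits $Q$ or has enough terminals to contain it, so all critical sets avoid $Q$.

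Thus (B) holds, and Theorem~\ref{route} yields a linkage. Hence there is no minimal counterexample.
\end{proof}

For odd $k$, Step 1 in the proof of Theorem~\ref{route} still gives loads of up to $k+1$, which a cut of size $k$ cannot carry. This is the main obstacle to proving the other half of the conjecture by the same method.

\end{document}
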